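\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\parskip\medskipamount

\newtheorem{thm}{Theorem}[section]
\newtheorem{Theorem}{Main Result}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\vd}{\vec{\mathsf{d}}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Short words and fixed point theorems for $\R$--buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that finitely many automorphisms of an $\R$--building, complete or not, have a common fixed point as soon as every product of at most $N$ of them has a fixed point, where $N$ depends only on the type of the building. This follows from an inequality between joint displacement and translation lengths, which also holds for infinite bounded sets.

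Secondly, we show that the maximal rate of escape of a finite set of automorphisms is attained by a periodic word. Finally, for type-preserving automorphisms, we prove that the least possible $N$ is $n+1$ in type $\mathsf A_n$ and is at most $3n^2$ in types $\mathsf B_n$ and $\mathsf D_n$.
\end{abstract}

\section{Introduction}

By the theorem of Bruhat and Tits~\cite{BT}, a bounded group of isometries of a complete $\R$--building has a fixed point. Struyve~\cite{Str} showed that completeness can be traded for finite generation of the group. It remains to recognize from the generators whether a group is bounded. For trees this is done by Serre's lemma~\cite[I.6.5]{Ser}: finitely many automorphisms have a common fixed point if each of them, and each product of two of them, is elliptic.

In higher rank, the known geometric results assume that \emph{all} elements of the group are elliptic. Parreau~\cite{Par03} deduced boundedness from this assumption for linear groups over valued fields which are generated by a bounded set. For finitely generated groups, a fixed point was obtained by Schillewaert, Struyve and Thomas in types $\widetilde{\mathsf A}_2$ and $\widetilde{\mathsf C}_2$~\cite{SST}, by Norin, Osajda and Przytycki for discrete buildings of dimension two~\cite{NOP}, and by Haettel and Osajda for discrete buildings of classical type~\cite{HO}. Recently Schillewaert~\cite[Theorem B]{Sch} settled the finitely generated case for all $\R$--buildings, using random walks. His theorem imposes infinitely many conditions and, as he points out, does not cover Parreau's bounded generating sets.

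Our first result is Serre's lemma for all $\R$--buildings. Only products of at most $N$ generators have to be tested, no inverses are needed, and $N$ depends only on the type. The result is quantitative and applies to bounded generating sets. Its proof does not use the results of the previous paragraph.

The second result concerns the joint spectral radius. Breuillard and Fujiwara~\cite{BF} asked for which spaces the maximal rate of escape of a finite set of isometries is the supremum of the rates of periodic words (the Berger--Wang identity). They proved this for symmetric spaces of non-compact type and for hyperbolic spaces, and showed that it fails for Euclidean spaces. We prove it for automorphisms of $\R$--buildings, and show that the supremum is attained. For operator norms of $d\times d$ matrices over a non-archimedean field, such a finiteness property is due to Breuillard~\cite[Theorem 7]{Bre}, with words of length $O(d\log d)$.

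The third result is about the size of $N$. The general proof gives a tower of exponentials, whereas the evident lower bound is the Coxeter number. We show that the Coxeter number is the exact answer in type $\mathsf A_n$, and we give a quadratic bound in the other classical types. We do not know whether the Coxeter number suffices in all types. These proofs adapt the lexicographic argument in Ufnarovskij's proof of Shestakov's conjecture on nilpotent matrix algebras~\cite{Ufn}. For matrices over a commutative field, the bound in type $\mathsf A_n$ is closely related to that work and to the resulting forms of Shirshov's height theorem~\cite{BBL}. Our proof is geometric, and includes skew fields and exotic buildings.

\section{Preliminaries}

\subsection{$\R$--buildings}

\subsubsection{Vector distance and automorphisms}
Let $W$ be a finite reflection group acting on $\A=\R^n$ without non-zero fixed vectors, and let $C$ be a closed fundamental chamber. Let $\varpi_1,\dots,\varpi_n$ be the unit vectors along the edges of $C$. Let $\alpha_1,\dots,\alpha_n$ be the linear forms of norm one with $\alpha_i(\varpi_i)>0$ and $\alpha_i(\varpi_j)=0$ for $i\ne j$. Recall that $\ip{\varpi_i}{\varpi_j}\ge0$. For $v,\chi\in C$ and $\sigma\in W$ one has $\ip{v}{\sigma\chi}\le\ip v\chi$, with equality only if $v$ and $\sigma\chi$ lie in a common chamber. We write $v^*$ for the vector of $C$ in the $W$--orbit of $-v$.

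Throughout, $(\Lambda,\dd)$ is an $\R$--building of type $W$ in the sense of~\cite{Tit86,Par00}, so its charts differ by elements of $W\ltimes\A$. It is a CAT(0)--space, and it need not be complete, discrete or thick. For $x,y\in\Lambda$ there is a unique $\vd(x,y)\in C$ such that some chart sends $0$ to $x$ and $\vd(x,y)$ to $y$. We have $|\vd(x,y)|=\dd(x,y)$ and $\vd(y,x)=\vd(x,y)^*$. The map $\vd(x,\cdot)$ is a retraction centered at $x$ followed by the folding of $\A$ onto $C$. Hence $\vd$ is $1$--Lipschitz in each variable.

Let $\Theta$ be the finite group of linear isometries preserving $C$. An isometry $g$ of $\Lambda$ is an \emph{automorphism} if there is a $\theta(g)\in\Theta$ with $\vd(gx,gy)=\theta(g)\vd(x,y)$ for all $x,y$. It is \emph{type-preserving} if $\theta(g)=1$. Some condition of this kind is needed because Euclidean spaces are $\R$--buildings: a finitely generated unbounded group of isometries of $\R^4$ can consist of elliptic elements (an example of Bass, see~\cite[Example 9.1]{BF}).

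\subsubsection{Residues}
The directions at a point $x$, with the angle metric, form a (weak) spherical building $\Lambda_x$, the \emph{residue} at $x$. The direction of the segment $[x,y]$ has \emph{type} $\vd(x,y)/\dd(x,y)$. We use two standard facts (see~\cite{Par00,KL}).
\begin{itemize}
\item[(R1)] Two segments with the same direction at $x$ share an initial segment.
\item[(R2)] A point and a germ of a sector lie in a common apartment.
\end{itemize}
Let $\chi\in C$ be a unit vector. Call $v\in C$ \emph{$\chi$--regular} if $\alpha_i(v)>0$ whenever $\alpha_i(\chi)>0$. If $\vd(x,y)$ is $\chi$--regular, then exactly one direction of type $\chi$ shares a chamber of $\Lambda_x$ with the direction of $[x,y]$. We denote it by $[x,y]_\chi$. It lies in the smallest simplex containing the direction of $[x,y]$, and every nearby direction lies in a simplex having this one as a face. Directions depend continuously on $y$, also when $y$ tends to a point at infinity~\cite[II.3.3, II.9.2]{BH}. This gives a third fact.
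\begin{itemize}
\item[(R3)] If $y$ moves along a path on which $\vd(x,y)$ stays $\chi$--regular, then $[x,y]_\chi$ is constant.
\end{itemize}

\subsubsection{Completeness}
\begin{thm}[\cite{Str}, Lemma 4.4 and Main Result 1]\label{struyve}
The building $\Lambda$ embeds in a complete $\R$--building $X$ of the same type, to which its isometries extend. A finitely generated bounded group of isometries of $\Lambda$ fixes a point of $\Lambda$.
\end{thm}

The building $X$ is an ultrapower of $\Lambda$ (see~\cite[Theorem 5.1.1]{KL}), so automorphisms extend to automorphisms with the same $\theta$. We give $X$ its maximal system of apartments. The classes of rays then form a spherical building $X_\infty$. The closure $\overline\Lambda$ of $\Lambda$ in $X$ is the completion of $\Lambda$. The nearest point projection $X\to\overline\Lambda$ is $1$--Lipschitz and commutes with the automorphisms of $\Lambda$.

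\subsection{CAT(0)--spaces}

Let $S$ be a set of automorphisms. A \emph{word} $w$ in $S$ is a finite sequence of elements of $S$, without inverses. It acts as their product, and $|w|$ is its length. The set of words of length $m$ is $S^m$. Put
\[
L(S,x)=\sup_{s\in S}\dd(x,sx),\qquad L(S)=\inf_{x\in X}L(S,x).
\]
The set $S$ is \emph{bounded} if $L(S,x)<\infty$. The \emph{translation length} of $g$ is $\ell(g)=\lim_m \dd(x,g^mx)/m$. It vanishes if $g$ is \emph{elliptic}, that is, if $g$ fixes a point of $\overline\Lambda$. For bounded $S$ put
\[
\lambda_N(S)=\sup_{1\le|w|\le N}\frac{\ell(w)}{|w|},\qquad
\rho(S)=\lim_{m\to\infty}\frac{L(S^m,x)}m=\inf_{m\ge1}\frac{L(S^m,x)}m .
\]
These numbers do not depend on $x$, and $\lambda_N(S)\le\rho(S)\le L(S)$. The function $L(S,\cdot)$ is convex. We need two facts on convex subsets of $X$.
\begin{itemize}
\item[(C1)] (Helly's theorem.) If every $n+1$ members of a finite family of closed convex subsets of $X$ meet, then all of them meet. This is~\cite{Iva}, since compact subsets of $X$ have dimension at most $n$ by~\cite[Corollary 6.1.1]{KL} and~\cite[Theorem A]{Kle}.
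\item[(C2)] A family of non-empty bounded closed convex subsets of $X$ which is directed by reverse inclusion has non-empty intersection~\cite[Theorem 14]{Mon}.
\end{itemize}

For a unit vector $\chi\in C$, a \emph{height function of type $\chi$} is a Busemann function $b$ on $X$ whose center $\xi\in X_\infty$ has type $\chi^*$. It is convex and $1$--Lipschitz. Write $\xi_y$ for the direction of the ray from $y$ to $\xi$. The initial slope of $b$ along a segment leaving $y$ in a direction $u$ is $-\cos\angle(u,\xi_y)$.

\section{Main results}

\begin{Theorem}\label{main1}
There are constants $N$ and $c$, depending only on the type $W$, with the following property. For every bounded set $S$ of automorphisms of $\Lambda$ and every $x\in\Lambda$, there is a point $y\in\overline\Lambda$ with
\[
L(S,y)\le c\,\lambda_N(S)\qquad\text{and}\qquad \dd(x,y)\le c\,L(S,x).
\]
In particular, if all words of length at most $N$ in $S$ are elliptic, then the group generated by $S$ is bounded. If moreover $S$ is finite, this group fixes a point of $\Lambda$ itself.
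\end{Theorem}

\begin{Theorem}\label{main2}
For every finite non-empty set $S$ of automorphisms of $\Lambda$ there is a non-empty word $w$ in $S$ with $\ell(w)=\rho(S)\,|w|$.
\end{Theorem}

Let $N(W)$ be the least integer such that, in every $\R$--building of type $W$, a bounded set of type-preserving automorphisms generates a bounded group whenever all its words of length at most $N(W)$ are elliptic.

\begin{Theorem}\label{main3}
One has $N(\mathsf A_n)=n+1$, and $N(W)\le 3n^2$ if $W$ is of type $\mathsf B_n=\mathsf C_n$ or $\mathsf D_n$. For every irreducible $W$, the number $N(W)$ is at least the Coxeter number.
\end{Theorem}

\section{Useful lemmas}

From now on we work in $X$. We call a height function $b$ of type $\chi$ \emph{tight} on $[y,z]$ if $b(z)-b(y)=\ip{\vd(y,z)}\chi$.

\begin{lemma}\label{tight}
Let $y\ne z$, let $v=\vd(y,z)$, and let $b$ be a height function of type $\chi$ with center $\xi$. Then $b(z)-b(y)\le\ip v\chi$. The function $b$ is tight on $[y,z]$ if and only if its initial slope at $y$ is $\ip v\chi/|v|$. In that case $\xi_z$ shares a chamber with the direction of $[z,y]$. Some height function of type $\chi$ is tight on $[y,z]$.
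\end{lemma}
\begin{proof}
Computing angles in apartments of residues, we see that each slope of $b$ along $[y,z]$ has the form $\ip v{\sigma\chi}/|v|$ with $\sigma\in W$. So it is at most $\ip v\chi/|v|$. As $b$ is convex, the first two claims follow. If $b$ is tight, the cosine of the angle between $\xi_z$ and $[z,y]$ is $\ip{v^*}{\chi^*}/|v|$, which forces a common chamber. For the last claim, take a chart sending $0,v$ to $y,z$, and let $\xi$ be the point at infinity in the direction $-\chi$.
\end{proof}

Thus $\ip{\vd(y,z)}\chi=\max_b\,(b(z)-b(y))$. So this function satisfies the triangle inequality and is convex in $z$.

The next lemma finds a point of small displacement. The functions $f_i$ in its proof are modelled on the extremal norms of Rota and Strang~\cite{RS}.

\begin{lemma}\label{center}
There is a constant $c_1$, depending only on $W$, such that $L(S)\le c_1\rho(S)$ for every finite set $S$ of automorphisms.
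\end{lemma}
\begin{proof}
Let $\widehat W=W\rtimes\Theta$. By avoiding finitely many hyperplanes at each step, choose unit vectors $\chi_1,\dots,\chi_n$ in the interior of $C$ such that $\phi_1,\dots,\phi_n$ are linearly independent for every choice of $\phi_i\in\widehat W\chi_i$. Put
\[
\dd_i(y,z)=\max_{\phi\in\widehat W\chi_i}\ip{\vd(y,z)}\phi .
\]
This function is invariant under all automorphisms and convex in $z$. It lies between $\dd$ and a positive multiple of $\dd$.

Fix $x\in X$ and $r>\rho(S)$, and put
\[
f_i(y)=\sup_w\big(\dd_i(x,wy)-r|w|\big)=\sup_w\big(\dd_i(w^{-1}x,y)-r|w|\big),
\]
where $w$ runs over all words, including the empty one. As $r>\rho(S)$, only finitely many words matter on any bounded set. So $f_i$ is continuous and convex, with bounded sublevel sets. Replacing $w$ by $ws$ gives
\begin{equation}\label{almost}
f_i(sy)\le f_i(y)+r\qquad(s\in S).
\end{equation}
Using (C2), minimize $f_1$ on $X$, then $f_2$ on the set of minima of $f_1$, and so on. Let $y_0$ be a point of the last of these sets.

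Consider a sector based at $y_0$, and write its points as $y_0+v$ with $v\in C$. Apply (R2) to its germ and to each of the finitely many relevant points $w^{-1}x$. This gives non-empty sets $\Phi_i\subseteq\widehat W\chi_i$ such that, for all small $v\in C$,
\[
f_i(y_0+v)-f_i(y_0)=\max_{\phi\in\Phi_i}\ip v\phi .
\]
If all these $n$ numbers are $\le0$, then by the choice of $y_0$ they all vanish. Then $v$ is orthogonal to some $\phi_i\in\Phi_i$ for each $i$, so $v=0$. Hence $\max\{\ip v\phi:\phi\in\bigcup\Phi_i\}$ is positive on $C\setminus\{0\}$. There are only finitely many possibilities for the sets $\Phi_i$, so this maximum is at least $|v|/c_1$, with $c_1$ depending only on $W$.

Every segment from $y_0$ lies in a sector based at $y_0$. So convexity gives
\[
\max_i\big(f_i(y)-f_i(y_0)\big)\ge \dd(y_0,y)/c_1\qquad\text{for all }y\in X .
\]
By~\eqref{almost} we obtain $L(S,y_0)\le c_1r$. Now let $r$ tend to $\rho(S)$.
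\end{proof}

For a single elliptic isometry, estimates like the following one appear in~\cite{Par00,Rou,RC,Sch}.

\begin{lemma}\label{near}
There is a constant $c_2$, depending only on $W$, with the following property. Let $S$ be a finite set of automorphisms, and suppose that $L(S,x)\le D$ and $t\le D$. If $Y=\{y\in X:L(S,y)\le t\}$ is non-empty, then $\dd(x,Y)\le c_2D$.
\end{lemma}
\begin{proof}
Choose $\kappa>0$ with $\max_i\alpha_i(v)\ge\kappa|v|$ on $C$, and put $c_2=(2|\Theta|+2)/\kappa$. Let $y$ be the point of $Y$ nearest to $x$, put $v=\vd(y,x)$, and suppose that $|v|>c_2D$.

For $s\in S$ we have $\theta(s)v=\vd(sy,sx)$, so $|\theta(s)v-v|\le 2D$. Hence $|\theta v-v|\le2|\Theta|D$ for all $\theta$ in the group $\Theta_0$ generated by $\theta(S)$. Take $i$ with $\alpha_i(v)\ge\kappa|v|$, and let $J$ be the $\Theta_0$--orbit of $i$. Then $\alpha_j(v)>2D$ for all $j\in J$. Let $\chi$ be the unit vector along $\sum_{j\in J}\varpi_j$. It is fixed by $\Theta_0$, and $\ip v\chi>0$.

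In a chart sending $0,v$ to $y,x$, consider the rays $\gamma(\tau)=\tau\chi$ and $x_\tau=v+\tau\chi$. They have the same endpoint $\xi\in X_\infty$. Let $s\in S$. For $z\in[sx,x]$ the vector $\vd(sy,z)$ is within $2D$ of $v$, and $\vd(sy,x_\tau)$ is within $D$ of $v+\tau\chi$. So all these vectors are $\chi$--regular. By (R3), letting $\tau\to\infty$,
\[
s\,[y,x]_\chi=[sy,sx]_\chi=[sy,x_\tau]_\chi=\xi_{sy}.
\]
By (R1), the ray $s\gamma$ therefore starts along the ray from $sy$ to $\xi$. The distance between asymptotic rays does not increase, so $\dd(\gamma(\tau),s\gamma(\tau))\le t$ for small $\tau$. As $S$ is finite, $\gamma(\tau)\in Y$ for small $\tau>0$. But then $\gamma(\tau)$ is nearer to $x$ than $y$ is, because $\ip v\chi>0$. This is a contradiction.
\end{proof}

\begin{cor}\label{helly}
Let $S$ be a bounded set of automorphisms of $\Lambda$, and let $x\in\Lambda$. Suppose that $L(S')\le t$ for all $S'\subseteq S$ with at most $n+1$ elements. Then there is a point $y\in\overline\Lambda$ with $L(S,y)\le t$ and $\dd(x,y)\le c_2L(S,x)$.
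\end{cor}
\begin{proof}
Put $D=L(S,x)$. If $D\le t$, take $y=x$. Otherwise let $S'\subseteq S$ be finite and let $t<t'\le D$. The set $\{y:L(S',y)\le t'\}$ is non-empty by (C1). By Lemma~\ref{near} it meets the closed ball of radius $c_2D$ around $x$. By (C2), all these intersections have a common point. Project this point to $\overline\Lambda$.
\end{proof}

We now turn to producing elements with positive translation length. The first step is a local-to-global principle of the kind used by Kapovich, Leeb and Porti~\cite{KLP}.

\begin{lemma}\label{closing}
Let $g$ be a type-preserving automorphism, and let $y$ be a point such that $v=\vd(y,gy)$ is $\chi$--regular. If $[y,gy]_\chi$ and $[y,g^{-1}y]_{\chi^*}$ are opposite, then $\ell(g)\ge\ip v\chi$.
\end{lemma}
\begin{proof}
Put $y_m=g^my$. Let $b$ be a height function of type $\chi$ whose center $\xi$ satisfies $\xi_{y_0}=[y_0,y_{-1}]_{\chi^*}$. Suppose that $\xi_{y_m}=[y_m,y_{m-1}]_{\chi^*}$. This direction is opposite to $[y_m,y_{m+1}]_\chi$, so the initial slope of $b$ along $[y_m,y_{m+1}]$ is $\ip v\chi/|v|$. By Lemma~\ref{tight}, $b$ is tight on this segment, and $\xi_{y_{m+1}}=[y_{m+1},y_m]_{\chi^*}$. By induction, $\dd(y,y_m)\ge b(y_m)-b(y)=m\ip v\chi$ for all $m\ge0$.
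\end{proof}

Call $\eta\in(0,1/16)$ \emph{admissible} for $\chi$ if every non-zero $v\in C$ with $\ip v\chi\ge(1-16\eta)|v|$ is $\chi$--regular. All sufficiently small $\eta$ are admissible.

\begin{lemma}\label{cut}
Let $\eta$ be admissible for $\chi$. Let $T$ be a finite set of automorphisms with $D=L(T,x)>0$, and let $w\in T^M$ satisfy $\ip{\vd(x,wx)}\chi\ge(1-\eta)DM$. Then $w$ factors as $u\,w_1\cdots w_r\,u'$, with all $w_k$ non-empty and $r+1\ge M/(2|T||\Theta|)$, in such a way that
\begin{itemize}
\item[\rm(a)] $\ell(w_k)\ge(1-16\eta)D|w_k|$ for each $k$;
\item[\rm(b)] $\sum_k\ell(w_k)\ge\ip{\vd(x,wx)}\chi-\dd(x,ux)-\dd(x,u'x)-D$.
\end{itemize}
\end{lemma}
\begin{proof}
Rescale so that $D=1$. Write $w=t_1\cdots t_M$, and put $g_j=t_1\cdots t_j$ and $x_j=g_jx$. Let $\gamma:[0,M]\to X$ be the broken geodesic with $\gamma(j)=x_j$ and constant speed on each piece. Let $b$ be a height function of type $\chi$ which is tight on $[x,wx]$. The function $e(t)=t-b(\gamma(t))$ is non-decreasing, and $e(M)-e(0)\le\eta M$.

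Call $j\in\{0,\dots,M-1\}$ \emph{good} if $e(l)-e(i)\le4\eta(l-i)$ for all integers $0\le i\le j<l\le M$. At least $M/2$ indices are good, by the usual proof of the maximal inequality. Indeed, cover the intervals $[j,j+1]$ with $j$ not good by a minimal family of intervals $[i,l]$ violating the inequality. No point lies in three of them, so their total length is at most $2\eta M/(4\eta)$.

Let $j$ be good, and let $y_j=\gamma(j+\frac12)$ be the midpoint of $[x_j,x_{j+1}]$. For $t\ge j+1$ put $\tau=t-j-\frac12$. Then
\[
e(t)-e(j+\tfrac12)\le4\eta(\tau+\tfrac32)\le16\eta\tau,
\]
and so
\begin{equation}\label{fast}
\ip{\vd(y_j,\gamma(t))}\chi\ge b(\gamma(t))-b(y_j)\ge(1-16\eta)\tau .
\end{equation}
Since $\dd(y_j,\gamma(t))\le\tau$, the vector $\vd(y_j,\gamma(t))$ is $\chi$--regular. In the same way $\vd(y_j,\gamma(t))$ is $\chi^*$--regular for $t\le j$. By (R3),
\begin{equation}\label{germs}
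\begin{aligned}
[y_j,\gamma(t)]_\chi&=[y_j,x_{j+1}]_\chi&&\text{for }t\ge j+1,\\
[y_j,\gamma(t)]_{\chi^*}&=[y_j,x_j]_{\chi^*}&&\text{for }t\le j.
\end{aligned}
\end{equation}
These two directions are opposite, as one sees in an apartment containing $[x_j,x_{j+1}]$.

Choose good indices $j_0<\dots<j_r$, with $r+1\ge M/(2|T||\Theta|)$, for which the pair $(t_{j+1},\theta(g_j))$ is the same. Cut $w$ after the positions $j_0,\dots,j_r$. Let $j=j_{k-1}$ and $l=j_k$. The element $g=g_lg_j^{-1}$ is type-preserving and conjugate to $w_k=g_j^{-1}g_l$. It maps $x_j,y_j,x_{j+1}$ to $x_l,y_l,x_{l+1}$. By~\eqref{germs},
\[
[y_j,gy_j]_\chi=[y_j,x_{j+1}]_\chi,\qquad
[y_j,g^{-1}y_j]_{\chi^*}=g^{-1}[y_l,y_j]_{\chi^*}=[y_j,x_j]_{\chi^*}.
\]
So Lemma~\ref{closing} applies, and $\ell(w_k)\ge b(y_l)-b(y_j)$. Now (a) follows from~\eqref{fast}. Summing over $k$, and using that $b$ is $1$--Lipschitz, gives (b).
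\end{proof}

\section{Proof of the first main result}

We first prove a uniform form of the Berger--Wang identity.

\begin{prop}\label{uniform}
For each $\varepsilon\in(0,1)$ and each integer $k\ge1$ there is an integer $N=N(W,\varepsilon,k)$ such that $\lambda_N(S)\ge(1-\varepsilon)\rho(S)$ for every set $S$ of at most $k$ automorphisms.
\end{prop}
\begin{proof}
For each unit vector $\chi\in C$ choose an admissible $\eta_\chi\le\varepsilon/16$. By compactness there are finitely many $\chi$ such that each $v\in C$ satisfies $\ip v\chi\ge(1-\eta_\chi/2)|v|$ for one of them. Let $\eta_0$ be the least of the corresponding numbers $\eta_\chi/2$, and choose $I\ge1$ with $2c_1(1-\eta_0)^I<1$. Define
\[
p_0=1,\qquad p_{i+1}=4|\Theta|\,k^{p_i}p_i,\qquad N=p_I .
\]

We may assume that $\rho=\rho(S)>0$. By Lemma~\ref{center} there is a point $x$ with $L(S,x)\le2c_1\rho$. Put $a(m)=L(S^m,x)$, so that $\rho\le a(m)/m\le2c_1\rho$ for all $m\geq 1$. By the choice of $I$, there is an $i<I$ with
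\[
a(p_{i+1})/p_{i+1}\ge(1-\eta_0)\,a(p_i)/p_i .
\]
Put $T=S^{p_i}$, $D=a(p_i)$ and $M=4|\Theta|k^{p_i}$. Then some $w\in T^M$ has $\dd(x,wx)\ge(1-\eta_0)DM$. Hence $\ip{\vd(x,wx)}\chi\ge(1-\eta_\chi)DM$ for one of the chosen vectors $\chi$. Lemma~\ref{cut} applies, with $r\ge1$. The factor $w_1$ is a word in $S$ of some length $m\le N$, and by (a)
\[
\ell(w_1)\ge(1-\varepsilon)\,m\,a(p_i)/p_i\ge(1-\varepsilon)\rho\, m. \qedhere
\]
\end{proof}

Now put $N=N(W,\frac12,n+1)$, and let $S$ be a bounded set of automorphisms of $\Lambda$. For $S'\subseteq S$ with at most $n+1$ elements, Lemma~\ref{center} and Proposition~\ref{uniform} give
\[
L(S')\le c_1\rho(S')\le2c_1\lambda_N(S).
\]
Corollary~\ref{helly} then yields the point $y$, with $c=\max(2c_1,c_2)$. If all words of length at most $N$ are elliptic, then $\lambda_N(S)=0$. So $S$ fixes $y$ and generates a bounded group. If $S$ is finite, Theorem~\ref{struyve} provides a fixed point in $\Lambda$. This proves Main Result~\ref{main1}.

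\section{Proof of the second main result}

Put $\rho=\rho(S)$. As $0\le\ell(w)\le\rho|w|$ for all words, we may assume that $\rho>0$. Fix $x$, and put $a(m)=L(S^m,x)$. For each $m$ choose $z_m\in S^m$ with $\dd(x,z_mx)=a(m)$. Let $m$ tend to infinity along a sequence of factorials for which $\vd(x,z_mx)/m$ converges. The limit is $\rho\chi$ for a unit vector $\chi\in C$.

Let $\eta$ be admissible for $\chi$, and choose $p$ with $(1-\eta)a(p)<\rho p$. For large $m$ in our sequence, Lemma~\ref{cut} applies to $z_m$, with $T=S^p$, $D=a(p)$ and $M=m/p$. It gives a factorization $z_m=u\,w_1\cdots w_r\,u'$ with $r\ge\kappa m$, where $\kappa>0$ does not depend on $m$. We measure all lengths in letters of $S$.

Since $a(j)/j\to\rho$, we have $\max_{j\le m}(a(j)-\rho j)=o(m)$. Hence
\[
\dd(x,ux)+\dd(x,u'x)\le\rho(|u|+|u'|)+o(m),
\]
and part (b) of the lemma gives
\[
\sum_{k=1}^r\big(\rho|w_k|-\ell(w_k)\big)\le o(m).
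\]
All terms of this sum are non-negative. At least $\kappa m/2$ of the words $w_k$ have length at most $2/\kappa$, and there are only finitely many words of such length. If $\rho|w|-\ell(w)$ were positive for all the non-empty ones, the sum would grow linearly in $m$. So it vanishes for one of them, which proves Main Result~\ref{main2}.

\begin{rem}
The length of an optimal word cannot be bounded in terms of the type alone. Consider the building of $\mathrm{SO}(2,M)$ over $\R((t))$, with $M\ge3$, which has type $\mathsf B_2$. Its standard vertex $x$ has the polar space of $\R^{2,M}$ as residue. Let $f_j$, for $j\in\mathbb Z/M$, be an orthonormal basis of $\R^M$. Consider the isotropic points $p_j=(1,0;f_j)$ and $q_j=(0,1;f_{j+1})$. Then $q_i$ is opposite to $p_j$ exactly when $j=i+1$.

Multiply $\mathrm{diag}(t^{-1},1,\dots,1,t)$, written in a Witt basis, on both sides by suitable real matrices. This gives elements $s_j$, all moving $x$ by the same distance $D$, such that $[x,s_jx]$ and $[x,s_j^{-1}x]$ have directions $p_j$ and $q_j$. A word $w$ has $\ell(w)=D|w|$ exactly when the broken geodesic of $www\cdots$ is a geodesic. This means that each $s_i$ is followed by $s_{i+1}$. So $\rho=D$, and the length of every optimal word is a multiple of $M$.
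\end{rem}

\section{Proof of the third main result}

\subsection{The lower bound}
Let $W$ be irreducible with Coxeter number $h$, and take $\Lambda=\A$. A Coxeter element $g$ fixes only the origin. It acts on some plane $\Pi$ (a line if $n=1$) as a rotation through $2\pi/h$. Let $g'$ be the conjugate of $g$ by a non-trivial translation along $\Pi$. A word of length $m$ in $\{g,g'\}$, with $0<m<h$, acts on $\Pi$ as a rotation through $2\pi m/h$, so it is elliptic. But $g$ and $g'$ have no common fixed point. Hence $N(W)\ge h$. In type $\mathsf A_n$ we have $h=n+1$.

By Corollary~\ref{helly}, for the upper bounds it is enough to show that $L(S)=0$ when $S$ is a finite set of type-preserving automorphisms whose short words are elliptic. In the rest of this section $\chi=\varpi_1$, all height functions have type $\chi$, and $\delta(y,z)=\ip{\vd(y,z)}\chi$. For an infinite word $\bw$, we write $\bw^{(j)}$ for the word obtained by deleting the first $j$ letters. Words are compared lexicographically, for some fixed order on the alphabet.

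\subsection{Type $\mathsf A_n$}
Here $\A=\{v\in\R^{n+1}:\sum v_i=0\}$. The function $\delta$ is proportional to the largest coordinate of $\vd$, and $\dd/n\le\delta\le\dd$. The building $X_\infty$ is the flag complex of a generalized projective space of dimension $n$~\cite[\S6]{Tit74}. We take the centers of the height functions as its points.

The next lemma is a geometric version of the fact that the tropical rank of a matrix is at most its rank~\cite{DSS}.

\begin{lemma}\label{exchange}
For all points $x_0,\dots,x_{n+1}$ and $y_0,\dots,y_{n+1}$ of $X$ there is a permutation $\sigma\ne1$ with $\sum_i\delta(x_i,y_{\sigma(i)})\ge\sum_i\delta(x_i,y_i)$.
\end{lemma}
\begin{proof}
We first prove the following claim. Let $p_0,\dots,p_k$ be a minimal dependent family of points of the projective space. Then there are height functions $b_i$ with centers $p_i$ such that $\max_ib_i$ is attained at least twice at every point of $X$.

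For $k=1$ the two centers coincide, and the claim is clear. For $k=2$ the points are distinct and lie on a line $m$. Choose a panel of $X_\infty$ which is completed to a chamber by each point of $m$. Consider the projection of $X$ to the corresponding panel tree~\cite{Tit86}. (If $n=1$, this tree is $X$.) The three chambers define three distinct ends of the tree, with Busemann functions $\beta_i$. In an apartment containing the $i$th chamber at infinity, $b_i$ is proportional to $v_1=\frac12(v_1-v_2)+\frac12(v_1+v_2)$. Such apartments cover $X$, and any two share a sector. So, up to an additive constant, $b_i$ is a fixed positive multiple of $\beta_i$ plus a fixed multiple of the Busemann function of the vertex $m$. Normalize the $\beta_i$ to vanish at the center of the tripod spanned by the three ends. Then their maximum is everywhere attained at least twice.

For $k\ge3$, the line $p_0p_1$ meets the span of $p_2,\dots,p_k$ in a point $q$. Both $(p_0,p_1,q)$ and $(q,p_2,\dots,p_k)$ are minimal dependent families. Apply induction to both, adding a constant so that the same function $b_q$ is used twice. At a given point of $X$, consider the maximum of all the functions. If $b_q$ attains it, then so does another function in each family. If not, two functions of one family attain it. This proves the claim.

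Now choose height functions $b_i$ which are tight on $[x_i,y_i]$. Their $n+2$ centers contain a minimal dependent family, with index set $J$. Add constants to the $b_j$, for $j\in J$, as in the claim. For each $j\in J$ there is then an index $\pi(j)\in J\setminus\{j\}$ with $b_{\pi(j)}(y_j)\ge b_j(y_j)$. Let $Z$ be a cycle of the map $\pi$. Then
\[
\sum_{j\in Z}\delta(x_{\pi(j)},y_j)\ge\sum_{j\in Z}\big(b_{\pi(j)}(y_j)-b_{\pi(j)}(x_{\pi(j)})\big)\ge\sum_{j\in Z}\delta(x_j,y_j).
\]
Take $\sigma$ to be the inverse of $\pi$ on $Z$, and the identity elsewhere.
\end{proof}

Let $S$ be a finite set of type-preserving automorphisms. We will show that
\begin{equation}\label{typeA}
\lambda_{n+1}(S)\ge\rho(S)/n .
\end{equation}
Together with Lemma~\ref{center}, this gives $N(\mathsf A_n)\le n+1$.

Fix $x$, and let $\mu=\lim_m\frac1m\max_{w\in S^m}\delta(x,wx)$, so that $\mu\ge\rho(S)/n$. Put $F(w)=\delta(x,wx)-\mu|w|$. Then $F(uv)\le F(u)+F(v)$, and there are words of every length with $F\ge0$. If $|w|\ge n+1$, write $w=u_iv_i$ with $|u_i|=i$, for $0\le i\le n+1$. Lemma~\ref{exchange}, applied to the points $u_i^{-1}x$ and $v_ix$, gives a permutation $\sigma\ne1$ with
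\begin{equation}\label{swap}
\sum_iF(u_iv_{\sigma(i)})\ge(n+2)F(w).
\end{equation}

We first show that $F$ is bounded above. For $\varepsilon>0$, let $w$ be a shortest word maximizing $F(w)-\varepsilon|w|$. If $|w|\ge n+1$, then by~\eqref{swap} all the words $u_iv_{\sigma(i)}$ are maximizers, since their total length is $(n+2)|w|$. One of them is shorter than $w$, which is impossible. So $|w|\le n$. Letting $\varepsilon\to0$ we obtain $F\le K$, where $K=\max_{|w|\le n}F(w)$.

Hence $\Phi=\limsup_{|w|\to\infty}F(w)$ is finite and non-negative. Let $\Omega$ be the set of infinite words which are letterwise limits of words $w_m$ with $F(w_m)\to\Phi$. This set is non-empty and compact, so it has a least element $\bw$. Take such a sequence $w_m\to\bw$. We may assume that the $u_i$ are prefixes of $\bw$, and that~\eqref{swap} holds for all $w_m$ with the same $\sigma$. Each term of~\eqref{swap} has upper limit at most $\Phi$, so each term tends to $\Phi$. Thus $u_i\bw^{(\sigma(i))}\in\Omega$, and by minimality $\bw^{(\sigma(i))}\ge\bw^{(i)}$ for all $i$.

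Going around a cycle of $\sigma$, we find $\bw^{(i)}=\bw^{(j)}$ for some $i<j\le n+1$. So $\bw=uzzz\cdots$ with $1\le|z|\le n+1$. For each $k$ the word $uz^k$ is a prefix of $w_m$ for large $m$. Hence $F(uz^k)\ge\Phi-K$. It follows that $\ell(z)\ge\mu|z|$, which proves~\eqref{typeA}.

\subsection{Types $\mathsf B_n$ and $\mathsf D_n$}
A building of type $\mathsf D_n$ becomes a weak building of type $\mathsf B_n$ when the Weyl group is enlarged. So assume that $C=\{v_1\ge\dots\ge v_n\ge0\}$. Then $\delta$ is the first coordinate of $\vd$. This is the $\ell^\infty$--metric, which is also the metric used in~\cite{HO}.

Each residue is the flag complex of a polar space of rank $n$~\cite[\S7]{Tit74}. In an apartment, the points of this polar space are the directions $\pm e_i$. We write $p\perp q$ if $p$ and $q$ are collinear or equal, that is, not opposite. Each set of the form $E^\perp$ is a subspace. Pairwise collinear points span a singular subspace, which is a generalized projective space of rank at most $n$. (Rank means dimension plus one.)

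Let $v=\vd(y,z)\ne0$, and suppose that exactly $r$ coordinates of $v$ equal $v_1$. In a chart sending $0,v$ to $y,z$, the points $e_1,\dots,e_r$ span a singular subspace $P(y,z)$ of the residue at $y$. It is a vertex of the smallest simplex containing the direction of $[y,z]$, so it does not depend on the chart. Lemma~\ref{tight} now reads as follows.
\begin{itemize}
\item[(T)] A height function with center $\xi$ is tight on $[y,z]$ if and only if $\xi_y\notin P(y,z)^\perp$. In that case $\xi_z\in P(z,y)$.
\end{itemize}

Let $S$ be a finite set of type-preserving automorphisms whose words of length at most $3n^2$ are elliptic. Suppose that $S$ has no common fixed point in $X$. We may take $S$ minimal with this property. Write $S=S_1\cup\{s\}$ with $s\notin S_1$. The fixed point sets $Y$ of $S_1$ and $Z$ of $s$ are non-empty, closed and disjoint.

Put $\Psi(y,z)=\sum_j2^{-j}v_j$, where $v=\vd(y,z)$, and fix $0<\varepsilon<2^{-n}/\sqrt n$. By Ekeland's variational principle~\cite{Eke}, there is a pair $(y,z)\in Y\times Z$ such that
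\begin{equation}\label{ekeland}
\Psi(y',z')\ge\Psi(y,z)-\varepsilon\big(\dd(y,y')+\dd(z,z')\big)
\end{equation}
for all $(y',z')\in Y\times Z$. Put $P=P(y,z)$, $Q=P(z,y)$ and $\Delta=\delta(y,z)>0$.

\begin{lemma}\label{noinv}
No $S_1$--invariant singular subspace $E\subseteq P^\perp$ meets $P$. Likewise, no $s$--invariant singular subspace of $Q^\perp$ meets $Q$.
\end{lemma}
\begin{proof}
Suppose that $E$ exists. It is a vertex of the residue at $y$, and so it is a direction fixed by $S_1$. By (R1), a short segment in this direction lies in $Y$. By (R2), we may assume that this segment and $z$ lie in an apartment, with $y=0$ and $z=v\in C$. The direction of $E$ is then given by a vector $\zeta\in\{0,\pm1\}^n$. With $r$ as above, the assumptions say that $\zeta_i\ge0$ for all $i\le r$, and that $\zeta_i=1$ for some $i\le r$.

Replace $y$ by $\tau\zeta$, for small $\tau>0$. The first $r-1$ coordinates of $\vd(y,z)$ do not increase. The $r$th drops by $\tau$, and the others increase by at most $\tau$. So $\Psi$ drops by at least $2^{-n}\tau$, contradicting~\eqref{ekeland}. The argument at $z$ is the same.
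\end{proof}

\begin{lemma}\label{escape}
For each point $p\in P$ there is a word $g$ in $S_1$, of length at most $2n-1$, with $p\notin(gP)^\perp$. For each point $q\in Q$ there is a $j$ with $0\le j\le n$ and $q\notin(s^jQ)^\perp$.
\end{lemma}
\begin{proof}
Suppose that the first claim fails. Then $gp\in P^\perp$ for all words $g$ in $S_1^{-1}$ of length at most $2n-1$. Let $U_j^\pm$ be the span of the points $g^{\pm1}p$, where $g$ runs over the words in $S_1^{-1}$ of length at most $j$. Then $U_i^+\perp U_j^-$ whenever $i+j\le2n-1$.

Consider the singular subspaces $E\ni p$ with $E\subseteq U^+_{k-1}\cap U^-_{k-1}$, where $k$ is the rank of $E$. The point $p$ is one of them. Take such an $E$ of maximal rank $k$. We claim that it is invariant. Otherwise $aE\ne E$ for some $a\in S_1^{-1}$. Let $E_j$ be the span of $E,aE,\dots,a^jE$.

Suppose that $E_0\subsetneq\dots\subsetneq E_{j-1}$ are singular. Then $k+j-1\le n$, so $2(k-1)+j\le2n-1$. Hence $a^jE\subseteq U^+_{k-1+j}$ is perpendicular to $E\subseteq U^-_{k-1}$. As $E_{j-1}$ and $aE_{j-1}$ are singular, so is $E_j$.

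The sequence therefore stops growing at a singular subspace $E_m$, with $m\ge1$, of rank at least $k+m$. This subspace is $a$--invariant. It lies in $U^+_{k-1+m}$. It also equals $a^{-m}E_m$, which lies in $U^-_{k-1+m}$. This contradicts the maximality of $k$. So $E$ is invariant, and $E\subseteq U^+_{n-1}\subseteq P^\perp$, contradicting Lemma~\ref{noinv}.

If the second claim fails, the $n+1$ points $q,s^{-1}q,\dots,s^{-n}q$ lie in $Q^\perp$ and are pairwise collinear. One of them lies in the span of the earlier ones. That span is $s$--invariant, again contradicting Lemma~\ref{noinv}.
\end{proof}

Let $T$ be the set of words $s^jg$, with $0\le j\le n$ and $g$ a word in $S_1$ of length at most $2n-1$. We use $T$ as a new alphabet. To a word $w=t_1\cdots t_m$ in $T$ we associate the broken geodesic through
\[
y,\ z,\ t_1y,\ t_1z,\ t_1t_2y,\ t_1t_2z,\ \dots,\ wy,\ wz .
\]
Each of its segments is an image of $[y,z]$, and so has $\delta$--length $\Delta$. Call $w$ \emph{straight} if some height function is tight on all these segments, or equivalently if $\delta(y,wz)=(2m+1)\Delta$. The empty word is straight, and so are the prefixes of a straight word.

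Every straight word $w$ extends to a longer one. Indeed, let $b$ be tight along $w$, with center $\xi$. By (T), we have $\xi_{wz}=wq$ for some $q\in Q$. For $j$ as in Lemma~\ref{escape}, the function $b$ is tight on $[wz,ws^jy]$. At the end of this segment the direction to $\xi$ is $ws^jp$, for some $p\in P$. For $g$ as in Lemma~\ref{escape}, the function $b$ is also tight on $[ws^jy,ws^jgz]$. So $ws^jg$ is straight.

Hence there is a least infinite word $\bw$ all of whose prefixes are straight. Suppose that $\bw^{(0)},\dots,\bw^{(n)}$ are distinct. Choose $m$ such that their prefixes $u_0,\dots,u_n$ of length $m$ are distinct. Let $w_j$ be the prefix of $\bw$ of length $j$, and let $b$ be tight along $w_{n+m}$, with center $\xi$. Define $q_j\in Q$ by $\xi_{w_jz}=w_jq_j$. Put
\[
K_i=\begin{cases}Q\cap P(z,u_iz)^\perp&\text{if }\delta(z,u_iz)=2m\Delta,\\ Q&\text{otherwise.}\end{cases}
\]
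This is a subspace of $Q$. By (T), we have $q_j\notin K_i$ if and only if $b(w_ju_iz)-b(w_jz)=2m\Delta$. So $q_i\notin K_i$.

If $u_i<u_j$, then $q_j\in K_i$. For otherwise $w_ju_i$ would be straight, and would extend to an infinite word with straight prefixes which is smaller than $\bw$. So no $q_i$ lies in the span of the points $q_j$ with $u_j>u_i$. This gives $n+1$ independent points in $Q$, whose rank is at most $n$, which is impossible.

Therefore $\bw=uvvv\cdots$, where $v$ has between $1$ and $n$ letters from $T$. As $\delta(y,uv^kz)\ge2k\Delta$ for all $k$, we have $\ell(v)>0$. But $v$ is a word in $S$ of length at most $n(3n-1)$, so it is elliptic. This contradiction proves Main Result~\ref{main3}.

\end{document}
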